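# Switching Sum-of-Squares Lower Bounds: from Random Graphs to Paley Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

Sum-of-Squares (SoS) lower bounds for cliques and independent sets rest on norm bounds for graph matrices of random inputs. Those norm bounds are false for Paley graphs, where SoS lower bounds were, to our knowledge, known only up to degree 4. We prove weaker norm bounds from one deterministic hypothesis, Weil's character sum estimate, and show that they yield SoS lower bounds of unbounded degree.

Our main application concerns the Paley graph conjecture, which predicts cancellation in $\sum_{u\in X,v\in Y}\chi(u-v)$ for all $X,Y\subseteq\mathbb F_p$ of sizes $p^{\alpha_1}$ and $p^{\alpha_2}$. Karatsuba's argument, a constant-degree SoS proof, gives this for $\alpha_1>1/2$ and every $\alpha_2>0$. We show that no low-degree SoS proof can lower the exponent $1/2$. If $\alpha_1+\alpha_2<1/2$, then degree $\Omega(\log p)$ certifies no cancellation at all, and any power saving requires degree $p^{\Omega(1)}$. We also show that degree $\Omega(\log p)$ cannot bound the clique number of the Paley graph below $p^{1/10-\epsilon}$.

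## 1 Introduction

The SoS hierarchy is known to certify poor bounds on cliques and independent sets in Erdős–Rényi graphs [BHKKMP19, JPRTX21, KPX24]. The proofs use the independence of the edges. Xu [Xu24] asked when such an analysis transfers to inputs with dependent edges, and treated random regular graphs. We study the extreme case of this question, in which the input has no randomness at all.

The standard test case is the Paley graph. Let $p$ be an odd prime and $\chi$ the quadratic character of $\mathbb F_p$. The *Paley matrix* has $A_{uv}=1$ if $u-v$ is a nonzero square, and $A_{uv}=-1$ otherwise. For $p\equiv1\pmod 4$ it is symmetric and defines the Paley graph.

Two long-standing problems ask for proofs that this matrix behaves randomly on small sets.

- The *Paley graph conjecture* (see [CG88]) says that $|\sum_{u\in X,v\in Y}\chi(u-v)|\le p^{-\delta}|X||Y|$ whenever $|X|,|Y|\ge p^\epsilon$, for some $\delta(\epsilon)>0$. Karatsuba [Kar91] proved it when one of the sets has size at least $p^{1/2+\epsilon}$.
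- The clique number is believed to be polylogarithmic. The best upper bound we know of is about $\sqrt{p/2}$ [HP21].

An SoS lower bound for these problems rules out a class of proofs. The class contains the spectral bound and Karatsuba's combination of Hölder's inequality with Weil's bound.

**Previous works on SoS for Paley graphs.** The degree-2 bound on the clique number is $\sqrt p$. Kunisky and Yu [KY23] proved that the degree-4 bound is $\Omega(p^{1/3})$, and gave numerical evidence that it is polynomially below $\sqrt p$. We know of no earlier bound $p^{\Omega(1)}$ with an exponent independent of the degree.

**Previous works on graph matrix norm bounds.** Norm bounds for independent entries appear in [BHKKMP19, AMP20, JPRTX21, KPX24], with sharp logarithmic factors in [XFQT26]. For random regular graphs, [Xu24] finds that the same bounds hold unless the shape has a floating component. For Paley graphs they fail by a polynomial factor even on connected shapes [KY23]. The known SoS lower bounds therefore cannot simply be switched over.

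**Our inputs.** We use only the following property. Logarithms are natural.

**Definition 1.1.** Let $0<\theta\le 1/2$. A matrix $A\in\{\pm1\}^{n\times n}$ is *$\theta$-Weil* if every nonempty set $S$ of columns satisfies
$$\Big|\sum_u\prod_{v\in S}A_{uv}\Big|\le |S|\,n^{1-\theta}\log n,$$
and the same holds for $A^\top$.

Weil's theorem gives $|\sum_u\chi(\prod_{v\in S}(u-v))|\le(|S|-1)\sqrt p$ for nonempty $S\subseteq \mathbb F_p$ [LN97, Theorem 5.41]. Hence the Paley matrix is $1/2$-Weil for large $p$.

### 1.1 Informal Statement of Our Results

**Theorem 1.2 (Informal version of Theorem 3.2 and Proposition 3.4).** Consider the Paley graph conjecture for sets of sizes $p^{\alpha_1}$ and $p^{\alpha_2}$, where $\alpha_1,\alpha_2>0$.

1. If $\alpha_1+\alpha_2<1/2$, then for some $c>0$, SoS of degree $c\log p$ cannot improve the trivial bound by a constant factor. For $0<\delta\le c$, SoS of degree $p^\delta$ cannot prove a saving of $p^{-\delta}$.
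2. If $\alpha_1>1/2$, constant-degree SoS proves a power saving. This is Karatsuba's argument.

Thus $1/2$ is the exact threshold in $\alpha_1$ for SoS to handle every $\alpha_2>0$.

**Theorem 1.3 (Informal version of Theorem 3.3).** SoS of degree $\Omega_\epsilon(\log p)$ cannot prove that the Paley graph has clique number below $p^{1/10-\epsilon}$.

Both lower bounds hold for every Weil matrix, with exponents proportional to $\theta$.

Some ranges remain open. For two sets of equal size we reach $p^{1/4-\epsilon}$, while SoS succeeds above $p^{1/2}$. For cliques our exponent is smaller than the degree-4 exponent of [KY23]; the gain is that it does not decay with the degree.

## 2 Graph Matrix Norm Bounds for Weil Matrices

### 2.1 Preliminaries on Graph Matrices

We work in two settings.

- In the *bipartite setting*, the ground set $\Omega$ is the disjoint union of the rows (side 1) and the columns (side 2). A pair is *allowed* if it has one point on each side.
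- In the *symmetric setting*, $A$ is symmetric, $\Omega=[n]$, and all pairs of distinct points are allowed.

We write $A_e$ for the entry at an allowed pair $e$, and $A_E=\prod_{e\in E}A_e$.

Our shapes record which vertices receive equal labels, so that they also cover intersection terms.

**Definition 2.1 (Shape).** A *shape* $\tau$ is a simple graph with boundary sets $U,V$ and a partition of its vertices into *classes*. No class contains two adjacent vertices, two vertices of $U$, or two vertices of $V$. Each vertex of $W=U\cap V$ forms its own class. In the bipartite setting every class has a side, and every edge joins the two sides.

A vertex is *repeated* if its class has another member. It is *inner* if it lies outside $U\cup V$.

**Definition 2.2 (Graph matrix).** A *labeling* assigns distinct points of $\Omega$ to the classes, respecting sides. Fix the labels of $W$. The matrix $M_\tau$ has rows indexed by labelings of $U\setminus W$ and columns indexed by labelings of $V\setminus W$. An entry is the sum of $A_{E(\tau)}$ over all labelings of $\tau$ that agree with its row and its column.

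Put
$$h(v)=1-\tfrac12\mathbf 1_{v\in U}-\tfrac12\mathbf 1_{v\in V},\qquad h=\sum_vh(v).$$
Let $h_1,h_2$ be the parts of this sum from the two sides. Let $b$ be the number of vertices outside $W$, so that $b/2\le h\le b$. Let $\xi$ be the number of vertices minus the number of classes. There are at most $2\xi$ repeated vertices.

**Definition 2.3 (Routed shape).** A shape is *routed* if it contains vertex-disjoint directed paths, possibly single vertices, with the following properties.

1. Every vertex of $U$ starts a path, and every vertex of $V$ ends a path.
2. Every path starts in $U$ or at a repeated vertex, and ends in $V$ or at a repeated vertex.
3. Every vertex on no path has at least one neighbor, and its neighbors lie in distinct classes.

A non-repeated vertex $v$ on a path meets exactly $2h(v)$ path edges.

### 2.2 Main Theorem on Norm Bounds

**Theorem 2.4.** Let $A$ be $\theta$-Weil, with $n$ large in terms of $\theta$. Let $N\le n^{\theta/4}$ and $\Lambda=8N^2\log n$. Every routed shape with at most $N$ vertices satisfies
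$$\|M_\tau\|\le\Lambda^b\,n^{h-\theta\max(h_1,h_2)}\quad\text{(bipartite setting)},$$
$$\|M_\tau\|\le\Lambda^b\,n^{h-\theta h/5}\quad\text{(symmetric setting)}.$$

For independent entries and no repeated vertices, the norm is about $n^{h/2}$ [AMP20]. Our bipartite bound with $\theta=1/2$ recovers all of this saving on whichever side we choose.

Some loss is unavoidable. Take a 4-cycle whose two side-1 vertices form $U$ and $V$. For the Paley matrix, its off-diagonal entries are $(\sum_vA_{uv}A_{u'v})^2-p=-p+O(1)$. The norm is therefore of order $p^2$. This matches Theorem 2.4, whereas independent entries give about $p^{3/2}$.

### 2.3 Basic Estimates

Give the classes outside $W$ independent uniform labels. Then
$$\|M_\tau\|=n^{h-\xi}\sup_{f,g}\big|\mathbb E\big[f\,g\,\mathbf 1_{\rm distinct}\,A_{E(\tau)}\big]\big|.\tag{1}$$
Here $f$ and $g$ are functions of the labels of $U\setminus W$ and $V\setminus W$ respectively. They have mean square 1 and vanish on tuples with a repeated entry.

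Put $\lambda=4Nn^{-\theta}\log n$, so that $n^{-1/2}\le\lambda$ and $2N\lambda\le1$. We use three facts.

**Fixing labels.** Suppose we fix some labels and bound the conditional expectation by a constant times the conditional $L^2$ norms of $f$ and $g$. By Cauchy–Schwarz, the same constant bounds the full expectation.

**Character sums.** Let $\psi(z)=\prod_v A_{zv}$ over a list of at most $2N$ labels, one of which occurs exactly once. Then $|\mathbb E_z\psi(z)|\le\lambda$. This remains true if $\psi$ is set to zero at up to $2N$ points.

**Removing distinctness.** We have
$$\mathbf 1[z_1,\dots,z_m\text{ distinct}]=\prod_j\Big(1-\sum_{i<j}\mathbf 1[z_i=z_j]\Big).$$
For $m\le N$ this expands into at most $N^m$ signed terms, each of which merges some variables. Merging $s$ variables contributes a factor $n^{1-s}$ to the expectation.

The next lemma is the classical combination of Cauchy–Schwarz with Weil's bound.

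**Lemma 2.5.** Let $m\le N$ and $T(z,y)=\prod_{i=1}^m\psi_i(z_i,y)$, where $\psi_i(z_i,y)=\prod_{j\in J_i}A_{z_iy_j}$ and $i\in J_i\subseteq[m]$. Set $T=0$ unless $y_1,\dots,y_m$ are distinct. Then $T$ has norm at most $(2\lambda)^{m/2}$ between the $L^2$ spaces of the uniform measures. The same holds if each $\psi_i$ is set to zero when $z_i\in\{y_1,\dots,y_m\}$.

*Proof.* The kernel of $T^*T$ is $\prod_i\mathbb E_{z_i}\psi_i(z_i,y)\psi_i(z_i,y')$. Its $i$-th factor has absolute value at most $\lambda$ unless $y_i'\in\{y_1,\dots,y_m\}$. For every $y$, the average of the absolute value of the kernel over $y'$ is therefore at most $(\lambda+m/n)^m\le(2\lambda)^m$. Apply the Schur test. ∎

### 2.4 The Bipartite Bound

By symmetry it suffices to prove $\|M_\tau\|\le N^bn^h(2\lambda)^{h_1}$.

In (1), remove the distinctness among the side-1 classes outside $W$. Keep all other distinctness conditions. This gives at most $N^b$ terms. Each is $n^{h-\xi'}$ times an expectation with coarser side-1 classes, where $\xi'$ is the new value of $\xi$. Terms that merge two vertices of $U$, or two of $V$, vanish. Consider one remaining term, and read "repeated" with respect to its classes.

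Call a non-repeated side-1 vertex outside $W$ *good* if it lies on no path, or if it has a non-repeated neighbor along its path. Let $h_{\rm good}$ be the sum of $h(v)$ over the good vertices.

If a non-repeated side-1 vertex $v$ is not good, all its $2h(v)$ path edges lead to repeated side-2 vertices. Each repeated vertex meets at most two path edges. So $h_1-h_{\rm good}$ is at most the total number of repeated vertices on the two sides, and
$$h_1\le h_{\rm good}+2\xi'.\tag{2}$$

Let $J$ be the set of good inner vertices. Let $P$ and $P'$ be the good vertices in $U$ and in $V$. Fix the labels of all other side-1 classes.

Given the side-2 labels $y$, the expectation factors over $J$, $P$ and $P'$, because no two side-1 vertices are adjacent. Every vertex of $J$ has a label that occurs exactly once among its neighbors, so it contributes a factor at most $\lambda$. The expectation is thus at most
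$$\lambda^{|J|}\,\mathbb E_y\big[\mathbf 1_{y\text{ distinct}}\,|F(y)|\,|G(y)|\big].$$
Here $F$ is the average, over the labels of $P$, of $f$ times the edges at $P$. The function $G$ is defined in the same way from $g$ and $P'$.

The path neighbors of the vertices of $P$ are distinct, non-repeated and outside $U$. In particular $f$ does not depend on their labels. Fix all other side-2 labels, and absorb the edges at those vertices into $f$. Lemma 2.5 gives
$$\|\mathbf 1_{y\text{ distinct}}F\|_2\le(2\lambda)^{|P|/2}\|f\|_2.$$
The same argument applies to $G$.

By Cauchy–Schwarz, the term is at most $n^{h-\xi'}(2\lambda)^{h_{\rm good}}$. By (2) and $n^{-1}\le(2\lambda)^2$, this is at most $n^h(2\lambda)^{h_1}$. ∎

### 2.5 The Symmetric Bound

Deleting the repeated vertices cuts the paths into segments. A segment with $a$ vertices contains a matching with $\lfloor a/2\rfloor$ edges. The sum of $h(v)$ over the segment is $a-1$ plus half the number of path edges leaving it, and each such edge leads to a repeated vertex.

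Take these matchings, together with a maximal matching among the non-repeated vertices on no path. Let $\mu$ be the total number of matching edges. Let $I$ be the independent set of non-repeated vertices that lie on no path and remain unmatched. Each repeated vertex accounts for at most 1 through its own $h(v)$, and at most 1 through its path edges. Hence
$$h\le2\mu+|I|+4\xi.\tag{3}$$
We bound the expectation in (1) in two ways.

First, fix all unmatched classes. Put the tail of each matched path edge on the left and its head on the right, and orient the other matching edges arbitrarily. Then $f$ depends only on left variables and $g$ only on right variables. Absorb into $f$ and $g$ all edges and distinctness conditions that do not join a left variable to a right variable. Lemma 2.5 gives the bound $(2\lambda)^{\mu/2}$.

Second, fix all classes outside $I$ and remove the distinctness within $I$. An unmerged variable contributes at most $\lambda$, by property 3 of Definition 2.3. A group of $s\ge2$ merged variables contributes at most $n^{1-s}\le\lambda^s$. This gives the bound $(N\lambda)^{|I|}$.

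Since $\max(\mu/2,|I|)\ge(2\mu+|I|)/5$, inequality (3) yields
$$\|M_\tau\|\le n^{h-\xi}(2N\lambda)^{(2\mu+|I|)/5}\le n^h(2N\lambda)^{h/5}.$$
This completes the proof of Theorem 2.4. ∎

## 3 Sum-of-Squares Lower Bounds from Matrix Norm Bounds

### 3.1 Our Results

**Definition 3.1.** A *pseudo-expectation of degree $2D$* is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $2D$ in variables $(x_v)_{v\in\Omega}$. It satisfies $\tilde{\mathbb E}1=1$, vanishes on multiples of $x_v^2-x_v$, and is nonnegative on squares. It *satisfies* a linear inequality $g\ge0$ if $\tilde{\mathbb E}[gf^2]\ge0$ whenever $\deg f<D$.

In the bipartite setting, let $s_i$ be the sum of the variables on side $i$, and let $B=\sum_{u,v}A_{uv}x_ux_v$, summed over rows $u$ and columns $v$. Define
$$\operatorname{bias}_{2D}(A;k_1,k_2)=\max\ \frac{\tilde{\mathbb E}B}{k_1k_2},$$
over pseudo-expectations satisfying $s_1\le k_1$ and $s_2\le k_2$. No degree-$2D$ SoS proof can bound $B/(k_1k_2)$ below this value.

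In the symmetric setting, define $\omega_{2D}(A)=\max\tilde{\mathbb E}\sum_vx_v$. The maximum is over pseudo-expectations that vanish on multiples of $x_ux_v$ whenever $u\ne v$ and $A_{uv}=-1$.

**Theorem 3.2.** For $0<\epsilon<\theta\le1/2$ there is $c>0$ with the following property. Let $A$ be $\theta$-Weil, and suppose that
$$k_1,k_2\ge n^\epsilon,\qquad k_1k_2\le n^{\theta-\epsilon},\qquad n^{-\epsilon/500}\le\beta\le1.$$
Then $\operatorname{bias}_{2D}(A;k_1,k_2)\ge(1-o(1))\beta$ for all $1\le D\le c\beta^{-1}\log n$.

**Theorem 3.3.** For $0<\epsilon<\theta/5$ there is $c>0$ such that every symmetric $\theta$-Weil matrix satisfies $\omega_{2D}(A)\ge(1-o(1))n^{\theta/5-\epsilon}$ for all $1\le D\le c\log n$.

Replacing $A$ by $-A$ gives the same bound for independent sets.

**Proposition 3.4 (Karatsuba's argument).** Fix $\epsilon>0$ and $m=\lceil1/\epsilon\rceil$. If $A$ is $1/2$-Weil, $k_1\ge n^{1/2+\epsilon}$, $k_2\ge n^\epsilon$ and $n$ is large, then $\operatorname{bias}_{4m}(A;k_1,k_2)\le2n^{-\epsilon/(4m)}$.

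Part 1 of Theorem 1.2 is Theorem 3.2 with $\beta=1$ and with $\beta=2p^{-\delta}$. Replacing the Paley matrix by the matrix $\chi(u-v)$ adds the nonnegative term $\sum x_ux_v$, over diagonal positions, to $B$. So the lower bound holds for that matrix too.

### 3.2 Technical Overview and the Moment Matrix

We use the pseudo-calibrated moments and the recursive factorization of [BHKKMP19]. We factor out the edges inside the boundaries, as in [JPRTX21]. The existing analyses compare separator sizes using the norm bounds for independent entries, which are false here. In their place we show that every term of the factorization is a routed shape, so that Theorem 2.4 applies to it.

Throughout, $n$ is large in terms of $\epsilon$ and $\theta$. Set
$$K=\Big\lfloor\frac{\epsilon\log n}{80\beta}\Big\rfloor,\qquad N=2K,\qquad\eta=n^{-\epsilon/8}.$$
Then $N\le n^{\epsilon/400}$ and $(1+\beta)^N\le n^{\epsilon/40}$, so
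$$N^8(1+\beta)^{2N}\Lambda\,n^{-\epsilon/4}\le\eta.\tag{4}$$

In the bipartite setting, choose $\kappa_1,\kappa_2\ge1$ with $\kappa_1\kappa_2\le n^{\theta-\epsilon}$, and put $\rho_v=\kappa_i/n$ on side $i$. In the symmetric setting, put $\rho_v=\kappa/n$ with $\kappa=n^{\theta/5-\epsilon}$. Since $h\ge b/2$ and $\max(h_1,h_2)\ge b/4$, Theorem 2.4 gives
$$\prod_v\rho_v^{h(v)}\cdot\|M_\tau\|\le(\Lambda n^{-\epsilon/4})^b\tag{5}$$
for every routed shape with at most $N$ vertices.

Write $x_S=\prod_{v\in S}x_v$ and $\rho^S=\prod_{v\in S}\rho_v$. Let $w(S)=\prod_e(1+\beta A_e)\ge0$, where the product is over the allowed pairs inside $S$. Define a functional on multilinear polynomials by
$$\Phi(x_S)=\sum_{E:\ |S\cup V(E)|\le K}\rho^{S\cup V(E)}\beta^{|E|}A_E.$$
Here $E$ ranges over sets of allowed pairs, and $V(E)$ is the set of points they touch. We extend $\Phi$ to all polynomials using $x_v^2=x_v$.

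**Lemma 3.5.** Let $W\subseteq\Omega$ and $|W|,j\le K$. Let $\mathcal C$ be a collection of edge sets, each having no edge inside $W$ and touching exactly $j$ points outside $W$. Suppose $\mathcal C$ is invariant under side-preserving permutations of $\Omega\setminus W$. Then
$$\Big|\sum_{E\in\mathcal C}\rho^{V(E)\setminus W}\beta^{|E|}A_E\Big|\le\eta^j.$$

*Proof.* Number the $j$ points. The sum becomes $1/j!$ times a sum over shapes with $U=V=W$, no repeated vertices and no isolated inner vertices. These shapes are routed by single-vertex paths. There are at most $2^j$ choices of sides, and the sum of $\beta^{|E|}$ over the edge sets is at most $(1+\beta)^{jN}$. Apply (5) and (4). ∎

Summing first over the edges inside $S$, we obtain
$$\Phi(x_S)=\rho^Sw(S)\,(1+O(\eta))\qquad\text{for }|S|\le K.\tag{6}$$

Let $\mathcal S_D$ be the family of sets $S$ with $|S|\le D$ and $w(S)>0$. It is closed under subsets and has at most $n^{2D}$ members. For a multilinear $f$ of degree at most $D$, let $\|f\|$ be the Euclidean norm of its coefficients on $\mathcal S_D$. By (6), the other coefficients do not affect $\Phi(f^2)$.

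**Proposition 3.6 (Approximate PSDness).** If $1\le D\le\epsilon K/200$ and $\deg f\le D$, then $\Phi(f^2)\ge-n^{-7D}\|f\|^2$.

The proof is in Appendix A.

### 3.3 Verification of the Constraints

Let $\Psi_D$ be the expectation over the indicator vector of a uniformly random member of $\mathcal S_D$. By Möbius inversion, the coefficients of $f$ on $\mathcal S_D$ are obtained from its values there by a matrix with entries in $\{0,\pm1\}$. Hence
$$\Psi_D(f^2)\ge|\mathcal S_D|^{-3}\|f\|^2\ge n^{-6D}\|f\|^2.\tag{7}$$
By Proposition 3.6, the normalization $\tilde{\mathbb E}_D$ of $\Phi+n^{-D}\Psi_D$ is a pseudo-expectation of degree $2D$. The normalizing constant is $1+O(\eta)$.

*Proof of Theorem 3.3.* Take $\beta=1$. Then $w(S)=0$ unless $S$ is a clique, so $\tilde{\mathbb E}_D$ satisfies the clique constraints. By (6), $\tilde{\mathbb E}_D\sum_vx_v\ge(1-o(1))\kappa$. ∎

*Proof of Theorem 3.2.* Put $\zeta=n^{-\epsilon/10}$, $\kappa_i=k_i/(1+\zeta)$ and $r=4\lceil25D/\epsilon\rceil$. For small $c$ we have $r\le\epsilon K/200$. Let $\tilde{\mathbb E}$ be the normalization of $\tilde{\mathbb E}_r+n^{-D}\Psi_D$. It is a pseudo-expectation of degree $2D$.

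**Objective value.** By (6) and the Weil condition,
$$\Phi(B)=\frac{\kappa_1\kappa_2}{n^2}\sum_{u,v}(A_{uv}+\beta)(1+O(\eta))=\kappa_1\kappa_2\,(\beta+O(\eta)).$$
The terms involving $\Psi_r$ and $\Psi_D$ contribute $O(1)$. Since $\eta=o(\beta)$, we get $\tilde{\mathbb E}B=(1+o(1))\beta k_1k_2$.

**Size constraints.** We treat side 1; side 2 is identical. Put $t=(s_1-\kappa_1)/(\zeta\kappa_1)$, so that $k_1-s_1=\zeta\kappa_1(1-t)$. We first show that
$$\tilde{\mathbb E}_r\,t^r\le n^{-\epsilon r/4}.\tag{8}$$

Let $\mathbb E_\rho$ be the expectation over independent Bernoulli variables with means $\rho_v$. For $|S|\le r$,
$$\Phi(x_S)=\sum_{|V(E)|\le K-r}\beta^{|E|}A_E\;\mathbb E_\rho[x_{V(E)}x_S]+e_S.$$
The edge sets counted in $e_S$ touch more than $K-2r$ points outside $S$. By Lemma 3.5,
$$|e_S|\le2(1+\beta)^{r^2}\eta^{K-2r}\le n^{-24r}.$$
The coefficients of $t^r$ have total absolute value at most $(2n)^r$. So the errors $e_S$ contribute at most $n^{-20r}$ to $\Phi(t^r)$.

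Next, $\mathbb E_\rho[x_{V(E)}t^r]$ equals $\rho^{V(E)}$ times the mean of $t^r$ when $s_1=j+\mathrm{Bin}(n-j,\kappa_1/n)$, where $j=|V(E)\cap\text{side }1|\le K$. By the standard moment bound for binomial variables, this mean is at most
$$\Big(\frac{O(N)}{\zeta\sqrt{\kappa_1}}\Big)^r\le n^{-\epsilon r/3}.$$
Group the edge sets by the number of points they touch on each side. Lemma 3.5 gives $|\Phi(t^r)|\le2n^{-\epsilon r/3}+n^{-20r}$. Also $n^{-r}\Psi_r(t^r)\le(n\zeta)^{-r}$. This proves (8).

Now let $\deg f\le D$. We may discard the coefficients of $f$ outside $\mathcal S_D$. The univariate polynomial $1-t+t^{r/2}$ is nonnegative, so it is a sum of squares. By Cauchy–Schwarz for pseudo-expectations,
$$\tilde{\mathbb E}_r[(1-t)f^2]\ge-\tilde{\mathbb E}_r[t^{r/2}f^2]\ge-(\tilde{\mathbb E}_rt^r)^{1/2}(\tilde{\mathbb E}_rf^4)^{1/2}\ge-n^{-\epsilon r/8}\,n^{2D}\|f\|^2.$$
The last step uses that the pseudo-expectation of a monomial lies in $[0,1]$. Hence $\tilde{\mathbb E}_r[(k_1-s_1)f^2]\ge-n^{-9D}\|f\|^2$.

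On the support of $\Psi_D$ we have $k_1-s_1\ge1$. So (7) gives $n^{-D}\Psi_D((k_1-s_1)f^2)\ge n^{-7D}\|f\|^2$. The sum of the two contributions is nonnegative, as required. ∎

### 3.4 The Matching Upper Bound

*Proof of Proposition 3.4.* For a row $u$, let $R_u=\sum_vA_{uv}x_v$. For $a>0$, the univariate polynomial $a-R+a^{1-2m}R^{2m}$ is nonnegative. Using $x_u^2=x_u$, this gives the SoS inequality
$$x_uR_u\le ax_u+a^{1-2m}R_u^{2m}.$$

Expand $\sum_uR_u^{2m}$ as a sum over $2m$-tuples of columns. Tuples in which every column occurs an even number of times contribute at most $n(2m)^ms_2^m$. Every other tuple has a coefficient of absolute value at most $2m\sqrt n\log n$.

Monomials are squares modulo $x_v^2=x_v$. So these comparisons hold under $\tilde{\mathbb E}$, and the size constraint gives $\tilde{\mathbb E}s_2^j\le k_2^j$ for $j\le 2m$. Since $k_2^m\ge n$, we obtain
$$\tilde{\mathbb E}\sum_uR_u^{2m}\le n^{1/2+\epsilon/2}k_2^{2m}.$$
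Take $a=\delta k_2$ with $\delta=n^{-\epsilon/(4m)}$. Then $\tilde{\mathbb E}B/(k_1k_2)\le\delta+\delta^{1-2m}n^{-\epsilon/2}=2\delta$. ∎

## A Deferred PSDness Analysis

We prove Proposition 3.6. Sections A.1 and A.2 give a self-contained version of the factorization of [BHKKMP19].

### A.1 Ribbons and Separators

A *diagram* is a graph whose vertices carry labels in $\Omega$, with boundary sets $U,V$ on each of which the labels are distinct. Its edges carry allowed pairs. Its *weight* is the product of $\rho$ over its vertices and of $\beta A_e$ over its edges. A *ribbon* is a diagram with distinct labels and no isolated inner vertex.

If the right boundary of $\sigma$ and the left boundary of $\tau$ carry the same labels, we obtain $\sigma\tau$ by gluing them along these boundaries only. Transposition exchanges $U$ and $V$.

For a set $Z$ of vertices with neighborhood $\Gamma(Z)$, put
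$$\partial Z=(U\cup\Gamma(Z))\setminus Z.$$
The function $|\partial Z|=|U\cup Z\cup\Gamma(Z)|-|Z|$ is submodular. By Menger's theorem, the maximum number of disjoint paths from $U$ to a set $Y$ is the minimum of $|\partial Z|$ over sets $Z$ disjoint from $Y$. We say that $U$ is *linked* to $Y$ if this number is $|U|$.

For a ribbon $\sigma$, let $Z_\sigma$ be the set of its vertices outside $V_\sigma$. We call $\sigma$ *left* if

- every edge meets $Z_\sigma$,
- $\partial Z_\sigma=V_\sigma$, and
- $|\partial Z|>|V_\sigma|$ for all $Z\subsetneq Z_\sigma$.

A left ribbon has $|V_\sigma|$ disjoint paths from $U_\sigma$ to $V_\sigma$. Also $|U_\sigma|>|V_\sigma|$ unless $Z_\sigma=\emptyset$. A ribbon is *middle* if $|U|=|V|$ and $U$ is linked to $V$.

**Lemma A.1.**

1. Let $\tau$ be a ribbon and $Y$ a set of its vertices. There is exactly one set $Z$ disjoint from $Y$ such that the edges meeting $Z$ form a left ribbon from $U$ to $\partial Z$, and $\partial Z$ is linked to $Y$ in $\tau-Z$.
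2. Suppose $\sigma$ is left and $\sigma\gamma$ has distinct labels. Then $\sigma\gamma$ is left if and only if $\gamma$ is left.

*Proof.* In $\tau-Z$ with left boundary $\partial Z$, the boundary of a set $Z'$ is $\partial(Z\cup Z')$. So the conditions in part 1 say that $|\partial Z|$ is strictly smaller than its value on every proper subset of $Z$, and at most its value on every superset disjoint from $Y$.

By submodularity there is a smallest minimizer $Z^*$ among sets disjoint from $Y$. It has both properties. If $Z$ has them too, then $|\partial(Z\cup Z^*)|\ge|\partial Z|$, and submodularity gives $|\partial(Z\cap Z^*)|\le|\partial Z^*|$. Hence $Z^*\subseteq Z$, and strictness forces $Z=Z^*$.

For part 2, the first sentence of the proof shows that $\gamma$ is left exactly when the conditions for $\sigma\gamma$ hold on sets containing $Z_\sigma$. If $Z\not\supseteq Z_\sigma$, then $|\partial(Z\cap Z_\sigma)|>|\partial Z_\sigma|$. Submodularity then gives $|\partial Z|>|\partial(Z\cup Z_\sigma)|$, so these sets impose no further condition. ∎

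### A.2 An Exact Factorization

All matrices below are indexed by subsets of $\Omega$ of size at most $D$. A family of diagrams defines a matrix by adding each weight at the position given by the boundary labels.

Let $M$ be the matrix of all ribbons. Let $L$ be the matrix of all left ribbons $\sigma$, with the factors $\rho_v$ for $v\in V_\sigma$ omitted.

Consider a triple $(\sigma,\tau,\sigma')$, with $\sigma,\sigma'$ left, for which $\sigma\tau\sigma'^\top$ is defined. Let $X\subseteq Z_\sigma$ and $X'\subseteq Z_{\sigma'}$ consist of the vertices that share their label with another vertex of $\sigma\tau\sigma'^\top$. The triple is *clean* if $X=X'=\emptyset$.

Let $\mathcal Q^{(0)}$ be the family of middle ribbons. Let $\mathcal Q^{(i+1)}$ consist of the triples $(\gamma,\tau,\gamma')$ such that

- $\tau\in\mathcal Q^{(i)}$, the ribbons $\gamma,\gamma'$ are left, and the triple is not clean;
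- $U_\gamma$ is linked to $V_\gamma\cup X$ in $\gamma$; and
- $U_{\gamma'}$ is linked to $V_{\gamma'}\cup X'$ in $\gamma'$.

We view such a triple as the diagram $\gamma\tau\gamma'^\top$, together with its division into ribbons, which we call *layers*. Each step increases $|U|+|V|$, so only $i\le2D$ occurs. Let $Q^{(i)}$ be the matrix of $\mathcal Q^{(i)}$, and put $Q=\sum_i(-1)^iQ^{(i)}$.

**Lemma A.2.** $M=LQL^\top$, as an identity of polynomials in the $\rho_v$.

*Proof.* Let $C_i$ be the matrix of the clean triples with $\tau\in\mathcal Q^{(i)}$.

Given a ribbon, apply Lemma A.1(1) from the left with $Y=V$. Then apply it to the remainder from the right, with $Y$ its left boundary. This writes the ribbon as $\sigma\tau\sigma'^\top$ with $\tau$ middle. Conversely, every clean triple with $\tau$ middle glues to a ribbon and satisfies the conditions of both cuts. By uniqueness, $M=C_0$.

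Now take a triple $(\sigma,\tau,\sigma')$ with $\tau\in\mathcal Q^{(i)}$ that is not clean. Lemma A.1(1) with $Y=V_\sigma\cup X$ gives $\sigma=\tilde\sigma\gamma$, and $\gamma$ is left by part 2. Similarly $\sigma'=\tilde\sigma'\gamma'$.

The vertices of $Z_{\tilde\sigma}$ and $Z_{\tilde\sigma'}$ share their labels with no other vertex. So $X$ and $X'$ are unchanged when computed in $\gamma\tau\gamma'^\top$. Thus $(\gamma,\tau,\gamma')\in\mathcal Q^{(i+1)}$, and it forms a clean triple with $\tilde\sigma$ and $\tilde\sigma'$.

Conversely, start from any such clean triple. Then $\tilde\sigma\gamma$ and $\tilde\sigma'\gamma'$ are left ribbons by part 2, and by uniqueness the cuts recover the given pieces. Hence $LQ^{(i)}L^\top=C_i+C_{i+1}$, and the alternating sum telescopes to $C_0$. ∎

### A.3 Every Term Is Routed

A diagram in $\mathcal Q^{(i)}$ determines a shape whose classes are the sets of vertices with equal labels. Its graph is simple, because a left ribbon has no edge inside its right boundary. The vertices of $W=U\cap V$ lie in every layer, so they are not repeated.

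**Lemma A.3.** This shape is routed.

*Proof.* We construct, by induction on $i$, paths that satisfy properties 1 and 2 of Definition 2.3 and cover the boundaries of all layers. For $i=0$ they exist by the definition of a middle ribbon.

Consider $(\gamma,\tau,\gamma')$. The subsets of $V_\gamma\cup X$ that are end sets of disjoint paths from $U_\gamma$ form the independent sets of a matroid [Per68]. This matroid has rank $|U_\gamma|$ by the linking condition. The set $V_\gamma$ is independent because $\gamma$ is left.

Extend $V_\gamma$ to a basis. We obtain disjoint paths in $\gamma$ that start at all vertices of $U_\gamma$. They end at all vertices of $V_\gamma$ and at some repeated vertices. Do the same in $\gamma'$, reverse those paths, and join both families to the paths of $\tau$. This completes the induction.

A vertex on no path is an inner vertex of a single layer. That layer is a ribbon, so property 3 holds. ∎

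### A.4 Bounding the Middle Matrix

The *degree* of a term is its number of factors $\rho_v$. Write $L_a$ and $Q_a$ for the parts of degree $a$, and $L_{\le K},Q_{\le K},M_{\le K}$ for the truncations. Then $M_{\le K}[S,T]=\Phi(x_Sx_T)$. Let $\Delta$ be the diagonal matrix with entries $\rho^Sw(S)$.

Adding or removing an edge inside $U$, or inside $V$, does not affect membership in $\mathcal Q^{(i)}$. Indeed, exactly one layer can hold a given such edge: the first one, moving inward, that is the middle ribbon or has an endpoint of the edge outside its inward boundary. The edge lies inside the outward boundary of that layer, where it affects neither $\partial$ nor linkedness.

Summing over these edges gives the factor
$$w(W)\,w_W(U)\,w_W(V)=\sqrt{w(U)w(V)}\cdot\sqrt{w_W(U)w_W(V)}.$$
Here $w_W(U)$ is the product of $1+\beta A_e$ over the allowed pairs in $U$ that are not inside $W$. The diagrams with $b=0$ sum to $\Delta$. Therefore
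$$Q_{\le K}=\Delta^{1/2}\Big(I+\sum_{b\ge1}\mathcal E_b\Big)\Delta^{1/2}.$$
The matrix $\mathcal E_b$ sums over diagrams that have at most $K$ vertices, $b$ of them outside $W$, and no edge inside $U$ or inside $V$. Each contributes
$$\pm\sqrt{w_W(U)w_W(V)}\;\prod_v\rho_v^{h(v)}\;\beta^{|E|}A_E.$$

**Lemma A.4.** $\|\mathcal E_b\|\le\eta^b$. The same bound holds for the part of $\mathcal E_b$ coming from diagrams with any prescribed total number of vertices.

*Proof.* Fix $u=|U\setminus W|$ and $u'=|V\setminus W|$, for which there are at most $N^2$ choices. Then fix the labels of $W$ and number the other $b$ vertices. The sum over diagrams becomes $1/b!$ times a sum of graph matrices of layered shapes.

A layered shape is specified by $i$, by its edges, and by the following data for each numbered vertex: its side, its class, its first and last layer, and its membership in $U$ and $V$. Apart from the edges, this gives at most $N^{5b}$ choices. The sum of $\beta^{|E|}$ over the edge sets is at most $(1+\beta)^{bN}$.

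The factor $\sqrt{w_W(U)w_W(V)}$ rescales rows and columns, and increases the norm by at most $(1+\beta)^{bN}$. By Lemma A.3 and (5), the block belonging to $W$ has norm at most
$$\big(N^5(1+\beta)^{2N}\Lambda n^{-\epsilon/4}\big)^b.$$

A set of size at most $D$ can be split into a set $W$ and an ordered $u$-tuple in at most $D^u$ ways. By Cauchy–Schwarz, summing the blocks over $W$ therefore costs a factor at most $D^{(u+u')/2}\le N^b$. Now apply (4). ∎

It follows that $Q_{\le K}\succeq0$.

### A.5 Wrapping Up

We claim that for $a\le K$,
$$\|Q_a\|\le n^{4D}\eta^a,\qquad\|L_a\|\le n^{4D}\eta^a.\tag{9}$$

A diagram counted in $Q_a$ has $b\ge a-D$. Also $\|\Delta\|\le(1+\beta)^{D^2}\le n^D$. The first bound follows from Lemma A.4.

For an entry $L_a[S,T]$, fix the edges inside $S\cup T$. Their choices have total weight at most $(1+\beta)^{2D^2}\le n^D$. The ribbons counted in this entry have at least $a-D$ inner vertices, and being left does not depend on the inner labels. Lemma 3.5 with $W=S\cup T$ bounds the entry by $n^D\eta^{a-D}\le n^{2D}\eta^a$. There are at most $n^{2D}$ rows and columns, which gives the second bound.

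By Lemma A.2, the difference $L_{\le K}Q_{\le K}L_{\le K}^\top-M_{\le K}$ is the sum of $L_aQ_{a'}L_{a''}^\top$ over all $a,a',a''\le K$ with $a+a'+a''>K$. Since $K\ge200D/\epsilon$, we have $\eta^K\le n^{-25D}$. By (9), the difference has norm at most
$$(K+1)^3\,n^{12D}\eta^K\le n^{-7D}.$$
Since $Q_{\le K}\succeq0$, we conclude that $M_{\le K}\succeq-n^{-7D}I$. This proves Proposition 3.6. ∎
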